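\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Par}{\mathrm{Par}}
\newcommand{\RHom}{\mathrm{RHom}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\End}{\mathrm{End}}
\newcommand{\St}{\mathrm{St}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\wt}{\mathrm{wt}}\newcommand{\Cl}{\mathrm{Cl}}\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cW}{\mathcal W}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}\newcommand{\fh}{\mathfrak h}
\newcommand{\bi}{\mathbf i}\newcommand{\bj}{\mathbf j}
\newcommand{\ba}{\mathbf a}\newcommand{\bc}{\mathbf c}
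\newcommand{\no}[1]{\medskip\noindent\textbf{#1} --- }

\begin{document}

\title[Cohomology of local shtuka spaces for $GL_n$]{The cohomology of local shtuka spaces for $GL_n$ at an arbitrary irreducible representation, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boyer computed each $\ell$-adic cohomology group of the Lubin--Tate tower. We determine each cohomology group of every local shtuka space for $GL_n$, for any cocharacter and any pair of isocrystals, at any irreducible representation. The Jacquet modules of these groups, with their Weil action, are Ext groups of explicit coherent complexes on a stack of representations of a quiver of type $A$. As applications, we bound the Frobenius weights in each degree, we prove a Zelevinsky duality for all these spaces, and we show that the alternating sum of the cohomology can have cancellation, already for $GL_4$.
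\end{abstract}

\maketitle

\section*{Introduction}

\no{0.1.} Let $K$ be a finite extension of $\mathbb Q_p$, with Weil group $W_K$, and let $k=\overline{\mathbb Q}_\ell$ with $\ell\ne p$. The cohomology of the Lubin--Tate tower of height $n$ carries actions of $GL_n(K)$, of $W_K$, and of the units of the division algebra of invariant $1/n$. Harris and Taylor \cite{HT} computed its cuspidal part and its alternating sum. Boyer \cite{Bo} separated the degrees.

Here is his result, with suitable normalizations. Let $\rho$ be a representation of the division algebra whose semisimple parameter is $\sigma_1\oplus\dots\oplus\sigma_s$, where $\sigma_{a+1}=\sigma_a(1)$. The contribution of $\rho$ to $H_c^{n-1+j}$ is zero unless $0\le j<s$, and it is then an explicit irreducible representation tensored with $\sigma_{j+1}^\vee$. Three features stand out. The weight determines the degree. The Zelevinsky involution reverses the degrees, as Fargues \cite{Fa} proved directly. Nothing cancels in the alternating sum.

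\no{0.2.} The Lubin--Tate tower is the simplest local shtuka space. In general one takes two vector bundles $\cE_b,\cE_{b'}$ of rank $n$ on the Fargues--Fontaine curve, with associated groups $G_b,G_{b'}$, and an algebraic representation $\xi$ of $GL_n$. For a smooth irreducible representation $\rho$ of $G_b$, put
\[
\cH^j_{b,b',\xi}[\rho]=H^j\bigl(i_{b'}^*\,T_\xi\, i_{b!}\,\rho\bigr),
\]
where $T_\xi$ is the Hecke operator of \cite{FS}. This is a representation of $G_{b'}\times W_K$ of finite length. Up to the usual shift and twist, it is the cohomology of the derived $\rho$-coinvariants of the compactly supported intersection cohomology of the space of modifications from $\cE_b$ to $\cE_{b'}$ bounded by $\xi$ \cite[IX.3]{FS}. For basic $b,b'$ the middle degree is $j=0$. Taking $b'=1$ and $\xi$ minuscule gives the Rapoport--Zink towers of $GL_n$.

\no{0.3.} We determine these groups with no condition on $b$, $b'$, $\xi$ or $\rho$. In particular the cuspidal support of $\rho$ may have arbitrary multiplicities.

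Write the semisimple parameter of $\rho$ as $\bigoplus_i\sigma_i\otimes A_i$, with the $\sigma_i$ irreducible and distinct, and $\sigma_{i+1}=\sigma_i(1)$. Let $X$ be the stack of families $u_i\in\End(A_i)$, $x_i:A_i\to A_{i+1}$ such that $u_{i+1}x_i=x_iu_i$, completed as in 2.1. To an ordered cuspidal datum $w$ for a group $G_b$ we attach a complex $\cS_w$ on $X$. It is the direct image of an explicit line bundle on a space of flags stable under $(u,x)$. To $\rho$ we attach the unique complex $\cF_\rho$, built from the $\cS_w$, whose multiplicities are those of the Jacquet modules of $\rho$ (Theorem 4.1). Let $J_w$ be the $w$-part of the Jacquet functor, and let $\cV_\xi$ be $\xi$ applied to the universal parameter.

\medskip\noindent\textbf{Theorem 1.} \emph{For all $b,b',\xi,\rho,j$, and every ordered cuspidal datum $w'$ for $G_{b'}$ with increasing slopes, there is a $W_K$-equivariant isomorphism}
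\[
J_{w'}\bigl(\cH^j_{b,b',\xi}[\rho]\bigr)\simeq\Ext^j_X(\cS_{w'},\cV_\xi\otimes\cF_\rho).
\]

The functors $J_{w'}$ determine the Jordan--H\"older constituents. For the Lubin--Tate tower the right side is computed in a few lines, and one recovers Boyer's theorem (10.4).

\no{0.4.} Theorem 1 allows us to decide what remains of the three features of 0.1. Write $\rho^*$ for the contragredient of the Zelevinsky--Aubert dual of $\rho$, and $r(\rho)$ for the number of terms in its cuspidal support. We state the basic case here; the general case is Theorem 4.2.

\medskip\noindent\textbf{Theorem 2.} \emph{Let $b,b'$ be basic and let $\rho$ have unitary central character. Let $\pi\otimes\sigma$ be an irreducible representation of $G_{b'}\times W_K$, with $\sigma$ of weight $v$.}
\begin{enumerate}
\item \emph{If $\pi\otimes\sigma$ occurs in $\cH^j_{b,b',\xi}[\rho]$, then $v\le 2j+r(\rho)-r(\pi)$.}
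\item \emph{The multiplicity of $\pi\otimes\sigma$ in $\cH^j_{b,b',\xi}[\rho]$ equals that of $\pi^*\otimes\sigma^\vee$ in $\cH^{j-v}_{b,b',\xi}[\rho^*]$.}
\end{enumerate}

On the Lubin--Tate tower, (1) is an equality in every degree and (2) is Fargues' duality. The third feature does not survive.

\medskip\noindent\textbf{Theorem 3.} \emph{Take $n=4$, $b=b'=1$ and the tempered representation $\rho=\St_3\times1$. For a suitable $\xi$, one irreducible representation of $GL_4(K)\times W_K$ occurs both in $\cH^0_{1,1,\xi}[\rho]$ and in an odd degree.}

\medskip
So the individual groups are not, in general, the terms of the reduced alternating sum. Theorem 1 gives them as Ext groups; we do not claim a closed combinatorial formula for their dimensions.

\no{0.5.} Let us describe earlier work. Dat \cite{Da} refined Boyer's theorem to the derived category and computed the monodromy. For general cocharacters, alternating sums were studied by Shin \cite{Sh} and by Hansen, Kaletha and Weinstein \cite{HKW}. Individual degrees were obtained for irreducible parameters by Hansen \cite{Ha} and Ansch\"utz--Le Bras \cite{AL}, and under genericity conditions that exclude monodromy by Hamann \cite{Hm} and Nguyen \cite{Ng}.

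A formula of the shape of Theorem 1 is predicted by the categorical conjecture of \cite{FS}. Hansen and Mann \cite{HM} prove that conjecture for $GL_n$, assuming that Whittaker coefficients are compatible with Eisenstein series. We do not assume this: we prove in \S9 the part of it that we need. Zhu \cite{Zh} proved a tame equivalence for his version of the automorphic category.

For $b=1$ the $\cS_w$ are local forms of the coherent Springer sheaves of \cite{BCHN,He}. Bertoloni Meli and Koshikawa \cite{BK} construct, on the spectral side, the cuspidal sheaves and generalized Springer sheaves that should correspond to the other strata. The idea that linear Koszul duality realizes the Iwahori--Matsumoto involution, which underlies Theorem 2(2), is due to Mirkovi\'c and Riche \cite{MR}.

\no{0.6.} The proof uses the theorems of Boyer and Dat only for $s=2$. We deform the parameter by unramified twists. Where the twists are distinct, Whittaker coefficients of Eisenstein series are easy to compute. Where two of them meet, we are reduced to parameters of length two. A vanishing theorem for negative Ext groups then extends the comparison across codimension two. This way of reducing to rank one is familiar from \cite{AJS}. Finally, an Artin vanishing argument fixes the cohomological degree of the cuspidal representations of the inner forms.

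\no{0.7.} \emph{The first part} fixes notation and recalls the results we use. \emph{The second part} states the theorems precisely. \emph{The third part} proves Theorem 1, and \emph{the fourth part} proves Theorems 2 and 3.

\part{Notation and reminders}

\section{Reminders on representations}

\no{1.1.} Fix $k\simeq\mathbb C$. Let $I$ index the irreducible smooth representations $\sigma_i$ of $W_K$, and put $g_i=\dim\sigma_i$. Define $i+1$ by $\sigma_{i+1}=\sigma_i(1)$, and $i^\vee$ by $\sigma_{i^\vee}=\sigma_i^\vee$. Let $\wt(i)\in\mathbb R$ be the weight of $\sigma_i$, so that $\wt(i+1)=\wt(i)-2$. Fix a total order on $I$ with $i<i+1$.

A dimension vector $d\in\mathbb N^{(I)}$ defines the semisimple parameter $\phi_d=\bigoplus\sigma_i^{d_i}$. It has rank $n=\sum d_ig_i$ and \emph{length} $s=\sum d_i$.

\no{1.2.} Let $\Delta=[i,i+m-1]$ be a segment and $\kappa\in\mathbb Z$. Let $\tau_{\Delta,\kappa}$ be the Jacquet--Langlands transfer of the generalized Steinberg representation $\St(\Delta)$ to the automorphism group of the semistable bundle of rank $mg_i$ and degree $\kappa$. It is cuspidal if and only if $\gcd(\kappa,m)=1$, and all cuspidal representations arise in this way \cite{Ta}. We then call $(\Delta,\kappa)$ a \emph{brick}, of slope $\kappa/mg_i$.

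A sequence $w=(\Delta_l,\kappa_l)_{1\le l\le r}$ of bricks has \emph{type} $(b,d)$ if the bundles add up to $\cE_b$ and the segments add up to $d$. It is \emph{increasing} or \emph{decreasing} if its slopes are weakly so. Put $w^\vee=(\Delta_l^\vee,\kappa_l)_l$, in the same order, and
\[
e(w)=\sum_l\kappa_l\,\wt(\Delta_l),
\]
where $\wt(\Delta)$ is the mean weight of $\Delta$.

\no{1.3.} A monotone $w$ of type $(b,d)$ defines a parabolic subgroup of $G_b$, upper triangular in the factor attached to each slope, and a cuspidal representation $\tau_w$ of its Levi quotient. For $\rho$ of finite length, let $m_w(\rho)$ be the multiplicity of $\tau_w$ in the normalized Jacquet module for the opposite parabolic.

The numbers $m_w(\rho)$ determine the semisimplification of $\rho$ \cite{Ze,Ta}, and $m_{w^\vee}(\rho^*)=m_w(\rho)$ by \cite[Th.~1.7]{Au}. If $\rho$ is irreducible and $m_w(\rho)\ne0$, we say that $\rho$ has parameter $\phi_d$, and we put $r(\rho)=r$ and $e(\rho)=e(w)$. Note that $e(\rho)=0$ if the central character of $\rho$ is unitary.

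\section{The stack of parameters near $\phi_d$}

\no{2.1.} Put $A_i=k^{d_i}$, $H=\prod GL(A_i)$, $\fh=\mathrm{Lie}\,H$ and $V=\bigoplus\Hom(A_i,A_{i+1})$. Let $Z=Z_d$ be the completion of $k[\fh]^H$ at $0$. It is a regular local ring. Define
\[
X=X_d=\bigl[\{(u,x)\in\fh\times V:[u,x]=0\}/H\bigr]\otimes_{k[\fh]^H}Z .
\]
The equations form a regular sequence, because $H$ has finitely many orbits on $V$. Base change to $Z$ is understood everywhere below. We write $D(X)$ for the quasi-coherent derived category.

A Weil--Deligne representation whose pseudo-character deforms that of $\phi_d$ splits canonically as $\bigoplus\sigma_i\otimes A_i$. Here $A_i$ is unramified with Frobenius $\exp(u_i)$, and the monodromy is a point $x\in V$ commuting with $u$. Thus $X$ and the stack $\Par$ of $L$-parameters have the same completion along the fibre above $\phi_d$.

Applying $\xi$ to the universal parameter gives the bundle $\cV_\xi$. The restriction of $\xi$ to $W_K\times H$ decomposes as
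\begin{equation}\label{dec}
\textstyle\bigoplus_W\sigma_W\otimes W,\qquad W\in\mathrm{Irr}(H).
\end{equation}
If the centre of $H$ acts on $W$ through $(z_i)\in\mathbb Z^I$, then $\sigma_W$ is pure of weight $\wt(W)=\sum z_i\wt(i)$.

\no{2.2.} Let $d=d^1+\dots+d^r$. Choose a graded flag $\bigoplus A_i=F_0\supset\dots\supset F_r=0$ with $F_{l-1}/F_l$ of dimension $d^l$. Let $P\subset H$, $\mathfrak p\subset\fh$ and $V_P\subset V$ consist of the elements that preserve it. Let $X_P$ be the quotient by $P$ of the derived zero locus of $[u,x]:\mathfrak p\times V_P\to V_P$. There is a map $q:X_P\to\prod X_{d^l}$ and a proper map $p:X_P\to X_d$. Put
\[
M_1\circ\dots\circ M_r=p_*q^*(M_1\boxtimes\dots\boxtimes M_r).
\]
This product is associative, and it preserves bounded coherent complexes.

\no{2.3.} For a word $\bi=(i_1,\dots,i_s)$ of content $d$ and for $\lambda\in\mathbb Z^s$, put
\[
\cS_{\bi,\lambda}=(\cO\otimes A_{i_1}^{\lambda_1})\circ\dots\circ(\cO\otimes A_{i_s}^{\lambda_s}),\qquad
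\omega(\bi,\lambda)=\tfrac12\textstyle\sum_a\lambda_a\wt(i_a).
\]
The ring $S=k[[t_1,\dots,t_s]]$ acts on $\cS_{\bi,\lambda}$, with $t_a$ the eigenvalue of $u$ on the $a$-th line.

Let $\bi_+$ and $\bi_-$ be the weakly increasing and the weakly decreasing word. For these two words, we call $\lambda$ \emph{dominant} if it decreases weakly along each run of equal letters. Let $f:\tilde\fh\to\fh$ be the Grothendieck--Springer map. We have $V_P=V$ for $\bi_+$ and $V_P=0$ for $\bi_-$. Hence $\cS_{\bi_+,\lambda}$ is the pullback of $f_*\cO(\lambda)$ to $X$, and $\cS_{\bi_-,\lambda}$ is its direct image along $\{x=0\}\subset X$.

\no{2.4. Lemma.} \emph{Let $W$ be a representation of $H$.}
\begin{enumerate}
\item \emph{$R\Gamma(X,W\otimes\cS_{\bi,\lambda})=0$ if some partial sum $\lambda_1+\dots+\lambda_a$ exceeds a constant depending on $W$. For trivial $W$ the constant is $0$.}
\item \emph{For dominant $\lambda$, $R\Gamma(X,W\otimes\cS_{\bi_-,\lambda})$ is a finite free $Z$-module in degree $0$.}
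\item \emph{$\RHom(\cS_{\bi_+,\lambda},\cS_{\bi_-,\mu})\otimes^L_Zk$ lies in degrees $\ge0$. It vanishes unless $\omega(\bi_+,\lambda)=\omega(\bi_-,\mu)$.}
\end{enumerate}

\begin{proof}
(1) This is the cohomology of the Borel subgroup $P$ with coefficients in $W\otimes\lambda$ tensored with a Koszul complex. The cocharacter that scales the first $a$ lines has nonnegative weights on the Koszul complex and on the dual of the nilradical of $\mathfrak p$. So there are no torus invariants.

(2) After $\otimes^L_Sk$ we get the cohomology of a dominant line bundle on the cotangent bundle of the flag variety. It sits in degree $0$ by \cite{Br}. So the module is free over $S$, hence over $Z$.

(3) By adjunction we may compute on $\fh/H$, where the dual of $f_*\cO(\lambda)$ is $f_*\cO(-\lambda)$. We get the $H$-invariant cohomology of a line bundle on the derived fibre of $\tilde\fh\times_\fh\tilde\fh$ above $0\in\fh/\!/H$. This fibre is quasi-smooth. Its underlying space is the Steinberg variety, which has the expected dimension, so the fibre is a classical scheme. The last assertion follows from the action of the centre of $H$.
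\end{proof}

\no{2.5.} Let $d$ be a segment $\Delta$, whose letters we number $1,\dots,m$. Let $Y\subset X$ be the locus $u_1=\dots=u_m$, and write $t$ for this common value. For $\kappa\in\mathbb Z$ put
\[
\chi_\kappa=\bigotimes_{a=1}^mA_a^{\lceil a\kappa/m\rceil-\lceil(a-1)\kappa/m\rceil},\qquad
\cB_{\Delta,\kappa}=\cO_Y\otimes\chi_\kappa,\qquad
\bar\cB_{\Delta,\kappa}=\cB_{\Delta,\kappa}/t .
\]
For a sequence $w$ of bricks, define
\[
\cS_w=\cB_{\Delta_1,\kappa_1}\circ\dots\circ\cB_{\Delta_r,\kappa_r}.
\]

\section{Reminders on sheaves on $\Bun_n$}

\no{3.1.} We use the category $D(\Bun_n,k)$ of \cite{FS}, with the six functors of \cite{Sc}, as in \cite{HHS}. For basic $b$ we identify a representation of $G_b$ with its extension by zero. The Hecke operators preserve compact objects and admissible objects, and $T_{\rm std}$ raises the degree by one. They extend to an action $*$ of $\mathrm{Perf}(\Par)$ \cite[IX.2, X.1]{FS}. The resulting semisimple parameters are the usual ones (\cite[IX.7]{FS}, \cite[Th.~1.0.3]{HKW}).

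\no{3.2.} Let $\cG'\circ\cG''$ be the normalized Eisenstein series $\mathrm{Eis}_!(\cG'\boxtimes\cG'')$ of \cite{HHS}, where $\cG'$ lives on the subbundle. This product is associative and preserves compact objects. Suppose that $\cG',\cG''$ live on components of slopes $\nu',\nu''$. Let $B$ be extended by zero from a quasi-compact open substack $U$. There is a constant $C_U$, equal to $0$ if $U$ is semistable, such that:
\begin{enumerate}
\item[(S1)] $\RHom(B,\cG'\circ\cG'')=0$ if $\nu'-\nu''>C_U$;
\item[(S2)] $\RHom(\cG'\circ\cG'',B)=0$ if $\nu''-\nu'>C_U$.
\end{enumerate}
Indeed, the slopes of the subbundles of bundles in $U$ are bounded above. This gives (S1). It also gives (S2), because the right adjoint of $\mathrm{Eis}_!$ is the $!$-constant term for the opposite parabolic (second adjunction, \cite{HHS}). We also use \cite[\S2.2]{HHS}:
\begin{enumerate}
\item[(S3)] On semistable strata of equal slopes, $\circ$ is normalized parabolic induction. For strictly decreasing slopes it is $i_{b!}$. For strictly increasing slopes it is the left adjoint of $i_b^*$.
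\end{enumerate}
Here $i_{b!}$ and $i_b^*$ are extension by zero and restriction, renormalized by the shift and modulus character that make (S3) true.

\no{3.3. Proposition.} \emph{Let $\xi$ be a representation of $GL_n^J$, with $J$ finite, and let $M$ be the Levi subgroup attached to $\cG_1\circ\dots\circ\cG_r$. Then $T_\xi(\cG_1\circ\dots\circ\cG_r)$ has a finite $W_K^J$-equivariant filtration with graded pieces $\mathrm{Eis}_!\,T_{\xi_\nu}(\boxtimes\,\cG_l)$. Here the $\xi_\nu$ are the weight spaces for the centre of $\hat M$. The filtration is functorial in $\xi$ and in the $\cG_l$. It is compatible with fusion and with the associativity of $\circ$. For $T=T_{\rm std}$ it is a triangle}
\[
\cG'\circ T\cG''\to T(\cG'\circ\cG'')\to T\cG'\circ\cG''.
\]

\begin{proof}
The argument is that of \cite{BG}. It is written out on the Fargues--Fontaine curve, for a Borel subgroup, in \cite[Th.~6.1]{Hm}. Let $Q$ be the parabolic. Our sheaf is a $!$-direct image from the stack of modifications $\cE_0\dashrightarrow\cE$ with a flag on $\cE_0$. Saturation gives a flag on $\cE$, and we stratify by its degrees. The strata are the components of the Hecke stack of $Q$, and excision gives the filtration.

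Map a stratum to the stack that remembers only the flagged bundle $\cE$ and the modification of its associated graded. Locally this map is $\mathrm{Gr}_Q\to\mathrm{Gr}_M$. By base change and the projection formula, the graded piece is therefore $\mathrm{Eis}_!$ of the Hecke operator whose kernel is the constant term of the Satake sheaf. The constant term is restriction to $\hat M$, up to a shift and a Tate twist. It is transitive and compatible with fusion \cite[VI.7, VI.9, VI.11]{FS}. The shift and the twist are cancelled by the normalization of $\mathrm{Eis}_!$, in agreement with \cite[IX.7.3]{FS}. For $T_{\rm std}$, the closed stratum is the one on which the subbundle is modified.
\end{proof}

\no{3.4.} Let $\cC_d$ be the category of sheaves that are torsion for the maximal ideal of $\cO(\Par)$ at $\phi_d$. By 2.1, $D(X)$ acts on it. Let $\Gamma$ be the right adjoint of its inclusion.

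For compact $B,B'$, the complex $\RHom(B,B')$ is bounded and its cohomology is finite over $\cO(\Par)$. Indeed the stalks of $B'$ are compact, and each Bernstein component of each $G_b$ is finite over $\cO(\Par)$. Hence $\RHom(\Gamma B,\Gamma B')=\RHom(B,B')\otimes Z$, and we regard $\Gamma B$ as the completion of $B$.

For a representation $\tau$ of an inner form, let $\hat\tau$ be its family of unramified twists, completed at the trivial character. Similarly $\widehat\St$ denotes the completed family of twists of $\St$. For a sequence of bricks put
\[
\Pi_w=\hat\tau_{\Delta_1,\kappa_1}\circ\dots\circ\hat\tau_{\Delta_r,\kappa_r}.
\]
For monotone $w$, let $P_w$ be the corresponding induced representation of $G_b$. The $P_w$ are the completions of Bernstein's projective generators. The functor $J_w=\Hom(P_w,-)$ is exact on representations of finite length, and $\dim J_w(\rho)=m_w(\rho)$. By (S3), for $B\in\cC_d$,
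\begin{equation}\label{stalk}
\Pi_w=i_{b!}P_w\ \ (w\text{ decreasing}),\qquad
\RHom(\Pi_w,B)=\RHom(P_w,i_b^*B)\ \ (w\text{ increasing}).
\end{equation}

By 3.3, excursion operators act on a product through its factors. So $\cC_{d'}\circ\cC_{d''}\subset\cC_{d'+d''}$, compatibly with the actions of the rings $Z$. Moreover $T_{\rm std}=\bigoplus\sigma_i\otimes(A_i*-)$, and the summands are cut out by $W_K$. Therefore 3.3 also holds for the functors $W*-$, where $W$ is a representation of $H$.

\no{3.5.} Let $\cW=\cW_d$ be the completed Gelfand--Graev representation of $GL_n(K)$. It is the projective cover of the generic representation with parameter $\phi_d$, and $\End(\cW)=Z$. For representations $\pi_l$ there is a functorial isomorphism
\begin{equation}\label{rodier}
\RHom(\cW,\pi_1\times\dots\times\pi_r)\simeq\RHom(\boxtimes\,\cW_{d^l},\boxtimes\,\pi_l).
\end{equation}
See \cite{BH,CS} for these facts. Let $\ba:D(X)\to\cC_d$ be the functor $M\mapsto M*\cW$, and let $\bc$ be its right adjoint. Thus
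\[
\bc(W*B)=W\otimes\bc B,\qquad R\Gamma(X,W\otimes\bc B)=\RHom(\cW,W*B).
\]

When $d$ is the single letter $i$, put $E_{i,\kappa}=A_i^\kappa*\cW$. In general put
\[
E_{\bi,\lambda}=E_{i_1,\lambda_1}\circ\dots\circ E_{i_s,\lambda_s}.
\]
Let $\cC_d^f$ be the thick subcategory generated by these objects. By 3.3, $W*E_{\bi,\lambda}$ is filtered by the $E_{\bi,\lambda+\nu}$, for $\nu$ a weight of $W$. By \eqref{rodier}, $\RHom(\cW,E_{\bi,0})=S$. The only irreducible quotient of $E_{\bi_+,0}$ is the generic one, so $E_{\bi_+,0}\simeq\cW\otimes_ZS$.

\no{3.6.} We use two results on cohomology.
\begin{enumerate}
\item[(K)] Let $(\Delta,\kappa)$ be a brick and let $\xi$ be irreducible of degree $-\kappa$. On regular elliptic elements, the virtual character of $i_1^*T_\xi\tau_{\Delta,\kappa}$ is that of $\dim\xi\cdot\St(\Delta)$ \cite[Th.~1.0.2]{HKW}.
\item[(LT)] Let $\Delta=[i,i+1]$, with Steinberg representation $\St$ and Speh representation $\Sp$. Then $T_{{\rm std}^\vee}\tau_{\Delta,1}$ has the two summands $\St\otimes\sigma_i^\vee$ and $\Sp[-1]\otimes\sigma_{i+1}^\vee$ \cite{Bo}, and its monodromy is nonzero \cite[Th.~A]{Da}.
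\end{enumerate}
With $\alpha=A_i\otimes A_{i+1}^{-1}$, (LT) says that $\alpha*\St\simeq\Sp[-1]$ and that $x:\alpha*\St\to\St$ is nonzero.

\part{The cohomology groups: statements}

\section{Statements of the theorems}

Fix $b$ and $d$. Let $\cS_b$ be the sum of the $\cS_w$ over the decreasing $w$ of type $(b,d)$. Put $\mathbb H_b=\End(\cS_b)$, and let $1_w\in\mathbb H_b$ be the projector onto $\cS_w$.

\no{4.1. Theorem.}
\begin{enumerate}
\item \emph{$\Ext^j(\cS_b,\cS_b)=0$ for $j\ne0$. There is an equivalence $\rho\mapsto L_\rho$ from finite length representations of $G_b$ with parameter $\phi_d$ to finite-dimensional right $\mathbb H_b$-modules. For irreducible $\rho$, $L_\rho$ is the only module with $\dim L_\rho1_w=m_w(\rho)$ for all $w$.}
\item \emph{Put $\cF_\rho=L_\rho\otimes^L_{\mathbb H_b}\cS_b$. For all $b',\xi,j$ and all increasing $w'$ of type $(b',d)$, we have, as representations of $W_K$,}
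\[
J_{w'}\bigl(\cH^j_{b,b',\xi}[\rho]\bigr)\simeq\Ext^j_X(\cS_{w'},\cV_\xi\otimes\cF_\rho).
\]
\item \emph{Suppose that $\rho$ is induced from essentially square integrable representations $\tau_{\Delta_l,\kappa_l}$, listed with decreasing slopes. Then $\cF_\rho\simeq\bar\cB_{\Delta_1,\kappa_1}\circ\dots\circ\bar\cB_{\Delta_r,\kappa_r}$.}
\end{enumerate}

Part (3) covers all standard modules and all tempered representations. By \eqref{dec}, the semisimplification of the Weil representation in (2) is
\begin{equation}\label{ss}
\textstyle\bigoplus_W\sigma_W\otimes\Ext^j_X(\cS_{w'},W\otimes\cF_\rho).
\end{equation}
For irreducible $\rho$, these Ext groups depend only on the quiver data, the degrees and slopes of the bricks, and the numbers $m_w(\rho)$. They involve neither $K$ nor $\ell$.

\no{4.2. Theorem.} \emph{Let $b,b',\xi$ be arbitrary. Let $\rho,\pi,\sigma$ be irreducible representations of $G_b$, $G_{b'}$, $W_K$, and put $v=\wt(\sigma)+e(\rho)-e(\pi)$.}
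\begin{enumerate}
\item \emph{If $\pi\otimes\sigma$ occurs in $\cH^j_{b,b',\xi}[\rho]$, then $v\le2j+r(\rho)-r(\pi)$.}
\item $\bigl[\cH^j_{b,b',\xi}[\rho]:\pi\otimes\sigma\bigr]=\bigl[\cH^{j-v}_{b,b',\xi}[\rho^*]:\pi^*\otimes\sigma^\vee\bigr]$. \emph{Both sides are zero if $v\notin\mathbb Z$.}
\end{enumerate}

\section{Outline of the proof}

Theorem 4.1 follows from two facts: $\bc$ is fully faithful on $\cC_d^f$, and $\bc\Pi_w\simeq\cS_w$. The main step is the isomorphism $\bc E_{\bi,\lambda}\simeq\cS_{\bi,\lambda}$.

Sections 6 and 7 treat lengths one and two. They yield triangles that relate neighbouring pairs $(\bi,\lambda)$. In \S8 we construct the isomorphism at the primes of $Z$ of height at most one. In \S9 the triangles show first that it extends to a morphism over $Z$, and then that this morphism is invertible. Section 10 passes from the $E_{\bi,\lambda}$ to the $\Pi_w$.

\part{Proof of the main theorem}

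\section{A vanishing lemma, and parameters of length one}

\no{6.1. Lemma.} \emph{Let $b,b'$ be basic, with degrees that differ by one. Let $T$ be the operator $T_{\rm std}$ or $T_{{\rm std}^\vee}$ that goes from $b$ to $b'$. Let $B,B'$ be finitely generated projective representations of $G_b,G_{b'}$. Then $\RHom(B',TB)$ lies in degrees $\ge-1$. The same holds after completion.}

\begin{proof}
Let $\cE,\cE'$ be the two bundles, with $\deg\cE'=\deg\cE+1$, and let $C$ be the completed algebraic closure of $K$. Let $\mathcal M$ be the space over $C$ of injections $\cE\to\cE'$ with cokernel supported at the point at infinity. Its finite levels are smooth of dimension $n-1$. By \cite[IX.3]{FS}, it suffices to show that their compactly supported cohomology vanishes in degrees $<n-2$.

We describe $\mathcal M$ by a determinant, as in \cite{SW}. We have $\mathcal Hom(\cE,\cE')\simeq\cO(1/n)^n$. By \cite[II.2.5]{FS}, its sections form the perfected open polydisc $\mathbb D^n$ over $C^\flat$. The determinant maps this polydisc to the perfected disc $\mathbb D$ of sections of $\cO(1)$. If $z$ is a section vanishing at infinity, then $\mathcal M=\det^{-1}(K^\times z)$.

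So $\mathcal M$ is exhausted by the quasi-compact opens $U=\mathbb B\cap\det^{-1}(\Sigma)$, where $\mathbb B$ is a closed polydisc and $\Sigma\subset K^\times z$ is compact open. The profinite set $\Sigma$ is a decreasing intersection of finite disjoint unions of closed discs. Hence $U$ is a cofiltered limit of perfections of affinoids of dimension $n$. Artin vanishing for affinoids \cite[Th.~7.3]{BM} gives $H^j(U,\mathbb F_\ell)=0$ for $j>n$.

The same holds for the quotient of $U$ by any small pro-$p$ subgroup, since its cohomology is a direct summand. By Poincar\'e duality this quotient has $H_c^j=0$ for $j<n-2$, with coefficients in $\mathbb F_\ell$ and hence in $\mathbb Z_\ell$. It remains to pass to the limit over $U$ and the level, and to take invariants. Completion is harmless by 3.4.
\end{proof}

\no{6.2. Lemma.} \emph{$E_{i,\kappa}\simeq\hat\tau_{[i],\kappa}$.}

\begin{proof}
This is known \cite{AL,Ha}; here is a proof. In each degree, only the basic stratum carries the parameter $\sigma_i$. Its completed block is the category of $k[[t]]$-modules. As $\mathrm{REnd}(E_{i,\kappa})=k[[t]]$, we get $E_{i,\kappa}\simeq\hat\tau_{[i],\kappa}[-j_\kappa]$, with $j_0=0$. By (K) each $j_\kappa$ is even, and by 6.1 we have $|j_{\kappa+1}-j_\kappa|\le1$.
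\end{proof}

\section{Parameters of length two}

We prove that $\bc E_{\bi,\lambda}\simeq\cS_{\bi,\lambda}$ for $s=2$. If the two letters differ, then $E_{\bi,\lambda}=\lambda*E_{\bi,0}$, so it is enough to treat $\lambda=0$.

\no{7.1.} \emph{Distinct letters $i,j$ with $j\ne i\pm1$.} Both $E_{i,0}\circ E_{j,0}$ and $E_{j,0}\circ E_{i,0}$ are isomorphic to $\cW$. Hence $E_{i,e}\circ E_{j,f}\simeq E_{j,f}\circ E_{i,e}$. Applying (S1) in one order or the other gives $\bc\cW=\cO$.

\no{7.2.} \emph{The letters $i,i+1$.} Here $\cO=S[x]/(xt)$ with $t=t_1-t_2$. Put $\cP=E_{i,0}\circ E_{i+1,0}=\cW$ and $\cQ=E_{i+1,0}\circ E_{i,0}$. The intertwining operators give exact sequences
\[
0\to\cQ\to\cP\to\widehat\St\to0,\qquad 0\to\cP\to\cQ\to\widehat\Sp\to0,
\]
whose last terms are killed by $t$.

The complex $\RHom(\cP,\alpha^m*\cQ)=\RHom(\alpha^{-m}*\cP,\cQ)$ vanishes for $m<0$ by (S1), and for $m>0$ by (S2). So $\bc\cQ=\cO/x$.

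By (LT), the cone of $x:\alpha*\St\to\St$ is the nonsplit extension $\cQ\otimes_Sk$. Thus the cone of $x$ on $\bc\St$ is $k$, in weight zero. Moreover $\RHom(\cW,\alpha^m*\St)=0$ for $m>0$, because this holds for $\cQ$ and, by (S1), for $\cP$. It follows that $\bc\St=k[x]$, and then that $\bc\widehat\St=(S/t)[x]$ by Nakayama's lemma. The first exact sequence now shows that the unit $\cO\to\bc\cP$ is an isomorphism.

By Nakayama's lemma again, $\alpha*\widehat\St[1]$ is a flat deformation of $\Sp$ over $k[[t_1]]$, so it is $\widehat\Sp$. Let $\cK$ be the cone of the composite $\alpha*\cP\to\alpha*\widehat\St\simeq\widehat\Sp[-1]\to\cP$. The octahedral axiom gives triangles
\begin{equation}\label{adj}
\cP\to\cK\to\alpha*\cP[1],\qquad \alpha*\cQ[1]\to\cK\to\cQ .
\end{equation}

\no{7.3.} \emph{Equal letters.} Now $H=GL(A)=GL_2$ and $X=\fh/H$. We omit the word from the notation. By 3.3 there are triangles
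\[
E_{(e,f+1)}\xrightarrow{\ \iota\ }A*E_{(e,f)}\xrightarrow{\ p\ }E_{(e+1,f)} .
\]
The filtration is compatible with the evaluation map $A^*\otimes A\to k$. So, under $A^*\simeq A\otimes\det^{-1}$, the map $\iota$ for $(e,f)$ is adjoint to the map $p$ for $(e-1,f)$. Therefore the single map $p:A*E_{(0,0)}\to E_{(1,0)}$ determines the whole system up to isomorphism: one takes adjoints, cones, fibres and twists by $\det$. The same is true of the system $\ba\cS_\lambda$. We compare the two initial maps.

Let $b$ be the stratum of $E_{(1,0)}$. The sheaf $E_{(0,1)}$ is supported on generizations of $b$. By 1.2, no generization other than $b$ carries the parameter $\phi_d$. So (S3) gives
\begin{equation}\label{swap}
E_{(e,e+1)}\simeq E_{(e+1,e)}.
\end{equation}
The completed block of $G_b$ is the category of $S$-modules. The triangle for $(0,0)$ is thus an exact sequence $0\to S\to(A*\cW)^2\to S\to0$, and $A*\cW$ is free of rank one.

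In the basis $1,t_1$ of $S$ over $Z$, the components of $p$ are $h$ and $t_1h=hu$, for some $h:A*\cW\to E_{(1,0)}$. Since $p$ is onto, $h$ is an isomorphism. On the other side $\cS_{(1,0)}=A\otimes\cO$, and $p$ has components $1$ and $u$. The two initial maps agree. Hence $\ba\cS_\lambda\simeq E_\lambda$ for all $\lambda$, compatibly with $\iota$ and $p$.

Let $N$ be the cone of $\cO\to\bc\cW$. For dominant $\lambda$ we have $R\Gamma(X,\cS_\lambda\otimes N)=0$. For $\lambda\ne0$ this follows from 2.4(1) and (S1); for $\lambda=0$ it follows from $\End(\cW)=Z$.

Let $W_{f,e}$ be the representation of highest weight $(f,e)$, taken to be zero if $f=e-1$. The scheme $\tilde\fh$ is a divisor of degree two in $\mathbb P^1\times\fh$. For $e<f$ this gives triangles
\begin{equation}\label{eq}
W_{f-1,e+1}\otimes\cO\to W_{f,e}\otimes\cO\to\cS_{(f,e)},\qquad
\cS_{(e,f)}\to W_{f,e}\otimes\cO\to W_{f-1,e+1}\otimes\cO .
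\end{equation}
Also $W_{e,e}\otimes\cO$ is a summand of $\cS_{(e,e)}$. So the dominant $\cS_\lambda$ generate $\mathrm{Perf}(X)$, and $N=0$. This proves $\bc E_\lambda\simeq\cS_\lambda$. We transport the triangles \eqref{eq} to $\cC_d$ by $\ba$.

\no{7.4.} In all three cases there is an \emph{intertwiner} between $E_{i,e}\circ E_{j,f}$ and $E_{j,f}\circ E_{i,e}$. It exchanges $t_1$ and $t_2$, and it becomes an isomorphism when $t_1-t_2$ is inverted. For $i=j$ and $e<f$ it is the composite $\cS_{(e,f)}\to W_{f,e}\otimes\cO\to\cS_{(f,e)}$. For $i=j$ and $e=f$ it comes from the involution of $S$.

After inverting $(t_1-t_2)^2$, the object $\cK$ and the objects $W*\cW$ of 7.3 become summands of sums of objects $E_{\bi,\lambda}$.

\no{7.5.} Let $s$ be arbitrary again. An \emph{elementary object} is a shift of a product
\[
M=E_{i_1,\lambda_1}\circ\dots\circ\cG\circ\dots\circ E_{i_s,\lambda_s}.
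\]
Here $\cG$ occupies two positions $a,a+1$. It is either some $E_{i,e}\circ E_{j,f}$, or $\chi*\cK$ for a character $\chi$, or $W_{f,e}*\cW$. Let $M^{\rm sp}$ be the product, in the sense of 2.2, of the images of the factors under $\bc$. We have just shown that $E_{\bi,\lambda}^{\rm sp}=\cS_{\bi,\lambda}$.

Inserting \eqref{adj} or \eqref{eq} in such products gives the \emph{elementary triangles}. Put $\omega(E_{\bi,\lambda})=\omega(\bi,\lambda)$. Let $\chi*\cK$ contribute $\frac12\wt(\chi)$ to $\omega$, let $W*\cW$ contribute $\frac12\wt(W)$, and put $\omega(M[1])=\omega(M)-1$. Since $\wt(\alpha)=2$, the three terms of an elementary triangle have the same $\omega$.

\no{7.6.} Unless $\bi=\bi_-$ and $\lambda$ is dominant, one of the following moves applies to $(\bi,\lambda)$.
\begin{enumerate}
\item[(M1)] $i_a<i_{a+1}\ne i_a+1$. By 7.1 we may exchange the two factors.
\item[(M2)] $i_{a+1}=i_a+1$. Let $\cP_l,\cK_l,\cQ_l$ be the elementary objects obtained by inserting $\alpha^l\chi*\cP$, $\alpha^l\chi*\cK$, $\alpha^l\chi*\cQ$, where $\chi$ is chosen so that $\cP_0=E_{\bi,\lambda}$. There are triangles
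\[
\cP_{l+1}\to\cP_l\to\cK_l,\qquad\cK_l\to\cQ_l\to\cQ_{l+1}[2].
\]
\item[(M3)] $\bi=\bi_-$, $i_a=i_{a+1}$ and $\lambda_a<\lambda_{a+1}$. By \eqref{eq}, $E_{\bi,\lambda}$ is the fibre of a map between two elementary objects. Both are iterated extensions of summands of objects $E_{\bi,\lambda'}$. Here $\lambda'$ is $\lambda$ with the two entries exchanged, or has a smaller sum of squares.
\end{enumerate}
So we may argue by induction: first on the number of pairs $a<a'$ with $i_a<i_{a'}$, then on $\sum\lambda_a^2$, then on the number of inversions of $\lambda$. Reading (M1) and (M2) backwards gives a second induction, which ends at $\bi_+$.

\section{The comparison in codimension one}

Let $d=d^1+\dots+d^r$, and let $Z'$ be the completed tensor product of the $Z_{d^l}$. It is finite over $Z$. Let $\delta\in Z'$ be the product of the differences of eigenvalues of $u$ that belong to different blocks.

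\no{8.1. Lemma.} \emph{For $\cG_l\in\cC^f_{d^l}$ there is a $Z'$-linear isomorphism of cohomology sheaves}
\[
\theta:H^*(\bc\cG_1\circ\dots\circ\bc\cG_r)[1/\delta]\xrightarrow{\ \sim\ }H^*\bc(\cG_1\circ\dots\circ\cG_r)[1/\delta],
\]
\emph{functorial in the $\cG_l$. Up to a unit of $Z'$, it is transitive with respect to grouping of factors, and for $s=2$ it agrees with the isomorphisms of \S7.}

\begin{proof}
We may assume that each $\cG_l$ lives in a single degree. Suppose that these degrees are not all zero. We claim that $\RHom(\cW,\cG_1\circ\dots\circ\cG_r)[1/\delta]=0$. It suffices to treat the case where the $\cG_l$ are of the form $E_{\bi,\lambda}$ and the total degree is zero. By 7.4 we may then move a block of positive degree to the front, and (S1) applies.

Suppose that all the degrees are zero. A subbundle of degree zero of a trivial bundle is trivial, and so is the quotient. The restriction of the product to the trivial stratum is therefore a parabolic induction, to which \eqref{rodier} applies.

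Apply these two remarks to the graded pieces of the filtration of $W*(\cG_1\circ\dots\circ\cG_r)$. At most one piece has all its degrees zero. We obtain
\[
H^*\bigl(X,W\otimes\bc(\cG_1\circ\dots\circ\cG_r)\bigr)[1/\delta]\simeq
H^*\bigl(\textstyle\prod X_{d^l},W\otimes\boxtimes\,\bc\cG_l\bigr)[1/\delta].
\]
By 3.3, these isomorphisms commute with morphisms of representations and with the Weil action on each leg. The matrix entries of the universal parameter generate the coordinate ring of $X$. So the isomorphisms commute with all maps between the bundles $W\otimes\cO$. Finally $q:X_P\to\prod X_{d^l}$ is an isomorphism where $\delta\ne0$. Hence the right side is also the cohomology of $W\otimes(\bc\cG_1\circ\dots\circ\bc\cG_r)[1/\delta]$. This defines $\theta$.

The filtrations are transitive, and \eqref{rodier} is unique up to a unit. This gives transitivity. For $s=2$, both $\theta$ and the isomorphisms of \S7 commute with the maps in the filtrations of the $A_i*E_{\bi,\lambda}$. They agree for $\lambda=0$, hence for all $\lambda$.
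\end{proof}

Over $\mathrm{Frac}\,Z$, the stack $X$ is a gerbe banded by a torus. A morphism in its derived category is therefore the same as a map of cohomology sheaves. So for every elementary $M$ we get a generic isomorphism $\theta_M:M^{\rm sp}\dashrightarrow\bc M$, functorial in the inserted factor $\cG$.

\no{8.2. Lemma.} \emph{For every prime $\mathfrak q\subset Z$ of height one, $\theta_M$ extends to an isomorphism over the completion $\hat Z_{\mathfrak q}$.}

\begin{proof}
Take the decomposition of $d$ with one block $\{a,a+1\}$ and all other blocks of length one. Over $\hat Z_{\mathfrak q}$, both sides split according to the primes $\mathfrak q'$ of $Z'$ above $\mathfrak q$.

Suppose that $\delta\notin\mathfrak q'$. If $\bc\cG$ is a sheaf, 8.1 gives the claim. Otherwise, by \eqref{adj} or \eqref{eq}, $\cG$ is up to shift the cone of a map between two objects for which this is so. We complete the two isomorphisms to an isomorphism of triangles. The third map is the natural one on the kernel and on the cokernel, so its generic fibre is $\theta_M$.

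Suppose that $\delta\in\mathfrak q'$. Then $(t_a-t_{a+1})^2\notin\mathfrak q'$. By 7.4 we may assume that $M=E_{\bi,\lambda}$, and work at a prime $(t_e-t_f)$ of $S$ with $e<f$. If $f>e+1$, the intertwiner in positions $e,e+1$ is invertible at this prime on both sides, and it commutes with $\theta$. This decreases $f-e$. When $f=e+1$, we are in the first case with $a=e$.
\end{proof}

\no{8.3. Lemma.} \emph{$E_{\bi_\pm,\lambda}$ lies in the thick subcategory generated by the objects $W*E_{\bi_\pm,0}$, where $W$ has the same central character as $\lambda$.}

\begin{proof}
By 3.3, representations of $H$ act factor by factor on a product whose factors have no letter in common. So we may assume that there is a single letter. The condition on the central character is then automatic. By (M3) we may assume that $\lambda$ is dominant. By 6.2 and (S3), $E_\lambda$ is then the extension by zero of a completed projective representation on a stratum $b_\lambda$.

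We use induction on $\lambda_1-\lambda_s$, and then on the dominance order. Constant $\lambda$ are clear. Otherwise choose $a$ with $\lambda_a>\lambda_{a+1}$, and put $\mu=\lambda-(1^a,0^{s-a})$. The object $B=\bigwedge^aA*E_\mu$ is filtered by the $E_{\mu+\epsilon}$, where $\epsilon$ is a permutation of $(1^a,0^{s-a})$. By \eqref{swap}, each of these is some $E_{\lambda'}$ with $\lambda'\le\lambda$ dominant.

The stratum $b_\lambda$ is closed in the support of $B$. The part of $B$ on it is an extension of projectives, hence a nonzero sum of copies of $E_\lambda$. The part on the complement is an extension of objects $E_{\lambda'}$ with $\lambda'<\lambda$. The excision triangle finishes the induction.
\end{proof}

\no{8.4. Proposition.} \emph{For dominant $\lambda$, $\theta$ extends to an isomorphism $\cS_{\bi_-,\lambda}\simeq\bc E_{\bi_-,\lambda}$.}

\begin{proof}
Consider $\RHom(E_{\bi_+,0},W*E_{\bi_-,0})=\RHom(W^**E_{\bi_+,0},E_{\bi_-,0})$, where $W$ has central character $(z_i)$ and $\sum z_i=0$. If some sum $\sum_{i>i_0}z_i$ is positive, the left side vanishes by (S1). If it is negative, the right side vanishes by (S2).

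By 8.3, $\RHom(\cW,E_{\bi_-,\mu})$ therefore vanishes unless $\mu$ has sum zero on each run of equal letters. If in addition $\mu$ is dominant and nonzero, some partial sum of $\mu$ is positive, and the complex vanishes by (S1). For $\mu=0$ it is $S$.

By \eqref{swap}, the functors $A_i*-$ and $A_i^**-$ send a dominant $E_{\bi_-,\mu}$ to an iterated extension of dominant ones. Every irreducible $W$ is a summand of a tensor product of the $A_i$ and $A_i^*$. Hence $\RHom(\cW,W*E_{\bi_-,\lambda})$ is a finite free $Z$-module in degree $0$.

By 2.4(2), both sides are thus sheaves whose isotypic components are finite free over $Z$. By 8.2, $\theta$ identifies these lattices at every prime of height one. So it identifies them over $Z$.
\end{proof}

\section{The comparison theorem}

\no{9.1. Lemma.} \emph{Let $M,N$ be elementary. Then $\bc N$ is bounded below, and}
\[
\RHom(M^{\rm sp},\bc N)\otimes^L_Zk\quad\textit{lies in degrees}\quad\ge\omega(N)-\omega(M).
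\]

\begin{proof}
By the elementary triangles we may assume that $M=E_{\bi,\lambda}$ and $N=E_{\bj,\mu}$. Fix $M$, and apply the induction of 7.6 to $N$. The moves (M1) and (M3) preserve the bound.

In (M2) we have $N=\cP_0$. The bound holds for the $\cQ_l$, hence for the $\cK_l$, and $\omega(\cK_l)=\omega(N)+l$. So the bound required of $N$ holds for the cones of the maps $\cP_l\to\cP_0$. By (S1), each isotypic component of $\bc\cP_l$ vanishes for large $l$. Hence $\varprojlim\bc\cP_l=0$, and $\bc N$ is the limit of the images of these cones. Limits preserve lower bounds.

Starting from 8.4, the same induction shows that $\bc E_{\bj,\mu}$ lies in degrees $\ge-\#\{a<a':j_a<j_{a'}\}$.

By 8.4 we are reduced to the case $\bc N=\cS_{\bi_-,\mu}$. We now apply the second induction to $M$. Suppose that $M=\cQ_0$. The $\cQ_l^{\rm sp}$ are bounded above uniformly in $l$, so $\varinjlim\cQ_l^{\rm sp}[2l]=0$. Thus $M^{\rm sp}$ is a colimit of iterated extensions of the objects $\cK_l^{\rm sp}[2l]$, $l\ge0$. These satisfy the bound because the $\cP_l$ do, and they have $\omega=\omega(M)-l$. We are reduced to $\bi=\bi_+$, which is 2.4(3).
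\end{proof}

\no{9.2. Proposition.} \emph{For all $(\bi,\lambda)$, $\theta$ extends uniquely to an isomorphism $\cS_{\bi,\lambda}\simeq\bc E_{\bi,\lambda}$.}

\begin{proof}
Let $M,N$ be elementary with $\omega(M)=\omega(N)$. Put
\[
C=\RHom(M^{\rm sp},\bc N)=\RHom(\ba M^{\rm sp},N).
\]
This complex of $Z$-modules is derived complete, because $\ba M^{\rm sp}$ is torsion. By 9.1, $C\otimes^L_ZL$ lies in degrees $\ge0$ when $L$ has finite length. The same follows for finitely generated $L$ by completeness, and then for all $L$. So $H^0(C\otimes^L_Z-)$ is left exact. Apply it to
\[
0\to Z\to\mathrm{Frac}\,Z\to\bigoplus_{\mathrm{ht}\,\mathfrak q=1}\mathrm{Frac}\,\hat Z_{\mathfrak q}/\hat Z_{\mathfrak q}.
\]
The formation of $C$ commutes with flat base change, since $M^{\rm sp}$ is coherent and $\bc N$ is bounded below. We obtain:
\begin{enumerate}
\item[$(*)$] There are no negative Ext groups from $M^{\rm sp}$ to $\bc N$. A morphism $M^{\rm sp}\to\bc N$ is determined by its generic fibre. A generic morphism extends over $Z$ if it extends over every $\hat Z_{\mathfrak q}$.
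\end{enumerate}
By 8.2, every $\theta_M$ therefore extends to a morphism.

These morphisms are compatible with the elementary triangles. Indeed, the first square commutes by $(*)$, and we complete it to a morphism of triangles. Generically an elementary triangle is a split short exact sequence. So the third map is $\theta$ generically, and hence equals $\theta$ by $(*)$.

We show that $\theta$ is invertible by the induction of 7.6, starting from 8.4. The moves (M1) and (M3) are immediate. In (M2), $\theta$ is invertible for the $\cQ_l$, hence for the $\cK_l$. Fix $W$. On $W$-isotypic components, $\theta$ is then invertible for $\cP_l$ if it is so for $\cP_{l+1}$. For large $l$ both its source and its target vanish on that component, by 2.4(1) and (S1). So $\theta$ is invertible for $\cP_0$.
\end{proof}

\no{9.3. Proposition.} \emph{The functor $\bc:\cC^f_d\to D^b_{\rm coh}(X)$ is fully faithful.}

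\begin{proof}
By 9.2, $\bc\cW$ is a summand of the trivial bundle $\cS_{\bi_+,0}$. Its module of global sections is $Z$. So the unit $\cO\to\bc\cW$ is an isomorphism.

Fix $B\in\cC^f_d$. Consider the objects $M$ for which $\RHom(M,B)\to\RHom(\bc M,\bc B)$ is invertible. They form a thick subcategory. It contains the $W*\cW$, and hence the $E_{\bi_+,\lambda}$ by 8.3.

We use the second induction of 7.6. If the subcategory contains the $\cP_l$, then it contains the $\cK_l$, and so the fibres of the maps $\cQ_0\to\cQ_l[2l]$. By (S2), $\RHom(\cQ_l,B)=0$ for large $l$. On the other side, $\RHom(\cQ_l^{\rm sp}[2l],\bc B)$ lies in degrees $\ge2l-C$, with $C$ independent of $l$. Letting $l$ grow, we see that the subcategory contains $\cQ_0$.
\end{proof}

\no{9.4. Proposition.} \emph{For $1\le l\le r$, let $\cG_l=\chi_l*B_l$. Here $\chi_l$ is a character of the group $H$ of $d^l$, and $B_l$ is a bounded complex of summands of finite sums of objects $E_{\bi,0}$. Then}
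\[
\bc(\cG_1\circ\dots\circ\cG_r)\simeq\bc\cG_1\circ\dots\circ\bc\cG_r .
\]

\begin{proof}
Suppose first that each $B_l$ is a single $E_{\bi,0}$. The product is then some $E_{\bj,\mu}$, and $\omega(\bj,\mu)$ depends only on the $\chi_l$. By 9.2 and transitivity, the map $\theta$ of 8.1 extends to an isomorphism. By $(*)$ it is functorial in the $B_l$.

Also by $(*)$, there are no negative Ext groups between these products, so their mapping spaces are discrete. Thus $\theta$ is an isomorphism of functors of $\infty$-categories on the additive categories generated by the $E_{\bi,0}$. It therefore extends to summands and to bounded complexes.
\end{proof}

Proposition 9.4 applies when each $B_l$ is a finite length representation of a split group, or a family $\widehat\St$. Indeed these have finite projective resolutions.

\section{Cuspidal representations of the inner forms}

\no{10.1.} Let $d$ be a segment $\Delta$ with letters $1,\dots,s$, and put $\alpha_a=A_a\otimes A_{a+1}^{-1}$. The equations of $X$ are $x_a(u_a-u_{a+1})=0$, so $X$ is a product of nodes and a line. For a word $\bi$, let $D(\bi)$ be the set of $a$ such that $a+1$ precedes $a$. Viewing $\lambda$ as a character of $H$, we have
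\[
\cS_{\bi,\lambda}=\lambda\otimes\cO/(x_a:a\in D(\bi)).
\]
On one node, resolve $\cO/x_a$ by multiplying alternately by $x_a$ and by $u_a-u_{a+1}$. For a character $\chi$ with $\chi-\lambda=\sum m_a\alpha_a$, this gives
\begin{equation}\label{node}
\RHom(\cS_{\bi,\lambda},\cO_Y\otimes\chi)=
\begin{cases}
k[[t]]\bigl[-\sum_{a\in D(\bi)}(2m_a-1)\bigr]&\text{if }D(\bi)=\{a:m_a>0\},\\
0&\text{otherwise.}
\end{cases}
\end{equation}

The sheaf $\cO_Y$ is the external product over the nodes of the complexes $u_a-u_{a+1}:\cO/x_a\to\cO$. So it is a complex of objects $\cS_{\bi,0}$. By 9.3 it comes from a complex of representations of $GL_n(K)$, whose Jacquet modules are given by \eqref{node}. We conclude that $\bc\widehat\St=\cO_Y$.

Let $\pi_D$ be the irreducible representation whose Jacquet module consists of the words with $D(\bi)=D$. On elliptic elements its character is $(-1)^{|D|}$ times that of $\St$. For $\chi=\sum m_a\alpha_a$ and $D=\{a:m_a>0\}$, formula \eqref{node} gives
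\begin{equation}\label{ell}
i_1^*(\chi*\St)\simeq\pi_D\bigl[-\textstyle\sum_{a\in D}(2m_a-1)\bigr].
\end{equation}

\no{10.2. Proposition.} \emph{For every brick, $\hat\tau_{\Delta,\kappa}\simeq\chi_\kappa*\widehat\St(\Delta)$. Consequently $\Pi_w\in\cC_d^f$ and $\bc\Pi_w\simeq\cS_w$ for every sequence $w$ of bricks.}

\begin{proof}
The second assertion follows from the first by 9.4. We prove the first by induction on the length $s$ of $\Delta$. The case $s=1$ is 6.2. Let $s\ge2$, let $\kappa$ be prime to $s$, and put $B=\chi_\kappa*\widehat\St$.

\emph{Support.} Put $\nu=\kappa/s$ and $f_a=\lceil a\nu\rceil-a\nu\in(0,1)$, for $1\le a<s$. Suppose that $\RHom(E_{\bi,\lambda},B)\ne0$. In the notation of \eqref{node},
\[
\lambda-(\nu,\dots,\nu)=\textstyle\sum(f_a-m_a)\alpha_a.
\]
Let $\epsilon$ be the indicator function of the letters in an initial subword of $\bi$. If $\epsilon_a>\epsilon_{a+1}$, then $a\notin D(\bi)$, so $m_a\le0$. If $\epsilon_a<\epsilon_{a+1}$, then $a\in D(\bi)$, so $m_a\ge1$. Hence $\sum(f_a-m_a)(\epsilon_a-\epsilon_{a+1})\ge0$. In other words, no initial subword has smaller slope than the whole word.

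Let $w$ be increasing and of non-basic type. By induction, $\Pi_w$ is built from objects $E_{\bi,\lambda}$ that do have such a subword. So $\RHom(\Pi_w,B)=0$. By \eqref{stalk}, $B$ is supported on the basic stratum. There the completed block is the category of $k[[t]]$-modules, and $\mathrm{REnd}(B)=k[[t]]$. Thus $B\simeq\hat\tau_{\Delta,\kappa}[-j_\kappa]$ for some integer $j_\kappa$.

\emph{Parity.} By \eqref{ell}, the virtual character of $i_1^*T_\xi(\chi_\kappa*\St)$ on elliptic elements is that of $\dim\xi\cdot\St$. Comparison with (K) shows that $j_\kappa$ is even.

\emph{Vanishing of $j_\kappa$.} Let $\kappa$ now be any integer. Cut $(\Delta,\kappa)$ into $\gcd(\kappa,s)$ consecutive bricks of equal length and degree, and let $\Pi_\kappa$ be their product, taken in the order of the letters. Then
\[
\bc\Pi_\kappa\simeq\cO_{Y_\kappa}\otimes\chi_\kappa[j_\kappa],\qquad
Y_\kappa=\{u_a=u_{a+1}\text{ whenever }a\kappa/s\notin\mathbb Z\}.
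\]
Here $j_\kappa=0$ if $\gcd(\kappa,s)>1$, by induction.

Consider the monomial $\prod_ax_a^{\lceil a(\kappa+1)/s\rceil-\lceil a\kappa/s\rceil}$. The exponent of $x_a$ is $1$ whenever $a\kappa/s\in\mathbb Z$. So in $\cO_{Y_\kappa}$ this monomial is killed by all the $u_a-u_{a+1}$. It therefore defines a nonzero map
\[
\cO_{Y_{\kappa+1}}\otimes\chi_{\kappa+1}\to A_s\otimes\cO_{Y_\kappa}\otimes\chi_\kappa .
\]
By 9.3, $\Ext^{j_{\kappa+1}-j_\kappa}(\Pi_{\kappa+1},T_{\rm std}\Pi_\kappa)\ne0$. Lemma 6.1 gives $j_{\kappa+1}\ge j_\kappa-1$, and parity gives $j_{\kappa+1}\ge j_\kappa$. As $j_\kappa$ vanishes on $s\mathbb Z$, it vanishes everywhere.
\end{proof}

\no{10.3.} \emph{Proof of Theorem 4.1.} By \eqref{stalk}, 9.3 and 10.2, we have $\mathrm{REnd}(\cS_b)=\mathrm{REnd}(\bigoplus P_w)$. Since $\bigoplus P_w$ is a completed projective generator, (1) holds with $L_\rho=\bigoplus J_w(\rho)$. The uniqueness follows from 1.3.

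The representation $\rho$ has a finite resolution by summands of sums of the $P_w$. Hence $i_{b!}\rho\in\cC_d^f$ and $\bc(i_{b!}\rho)=\cF_\rho$. Therefore
\[
\RHom(P_{w'},i_{b'}^*T_\xi i_{b!}\rho)=\RHom(\Pi_{w'},\cV_\xi*i_{b!}\rho)=\RHom(\cS_{w'},\cV_\xi\otimes\cF_\rho).
\]
On each term $W_K$ acts through $\cV_\xi$. This proves (2).

For (3), take first a single segment, with $\kappa$ arbitrary. Argue as in 10.1, but only at the nodes $a$ with $a\kappa/s\in\mathbb Z$. This shows that $\bar\cB_{\Delta,\kappa}$ is a complex of objects $\cS_w$ of basic type. It also shows that $\RHom(\cS_w,\bar\cB_{\Delta,\kappa})$ is $k$ when the bricks of $w$ are in the order of the letters, and is zero otherwise. These are the Jacquet multiplicities of $\tau_{\Delta,\kappa}$. So $\tau_{\Delta,\kappa}\simeq\chi_\kappa*\St(\Delta)$. The general case follows from (S3) and 9.4. \qed

\no{10.4.} \emph{The Lubin--Tate tower.} Take $\kappa=1$ and $\xi={\rm std}^\vee$. Then $\chi_1=A_1$ and $\chi_1\otimes A_{j+1}^{-1}=\alpha_1+\dots+\alpha_j$. So \eqref{ell} gives
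\[
\cH^j_{b,1,\xi}[\tau_{\Delta,1}]=\pi_{\{1,\dots,j\}}\otimes\sigma_{j+1}^\vee\qquad(0\le j<s),
\]
and zero in the other degrees. This is Boyer's theorem. If $\wt(\Delta)=0$, the weight is $2j+1-s$, which is the bound of 4.2(1).

\part{Complements and applications}

\section{Frobenius weights}

We prove 4.2(1). For a brick of length $m$, the numbers $\lceil a\kappa/m\rceil-a\kappa/m$ add up to $(m-1)/2$. So $\wt(\chi_\kappa)=\kappa\,\wt(\Delta)+m-1$. By 10.2, if $w$ has $r$ bricks, then $\Pi_w$ has a finite left resolution by summands of sums of objects $E_{\bi,\lambda}$ with
\[
\omega(\bi,\lambda)=\omega_w:=\tfrac12\bigl(e(w)+s-r\bigr).
\]

Let $\cC^{\ge c}$ be the class of $B\in\cC^f_d$ such that $\RHom(E_{\bi,\lambda},B)$ lies in degrees $\ge c-\omega(\bi,\lambda)$ for all $(\bi,\lambda)$. Put $\bar E_{\bj,\mu}=E_{\bj,\mu}\otimes^L_Sk$. The complex $\cS_{\bj,\mu}\otimes^L_Zk$ is an iterated self-extension of $\bc\bar E_{\bj,\mu}$. Looking at the lowest nonzero Ext group, we deduce from 9.1 that $\bar E_{\bj,\mu}\in\cC^{\ge\omega(\bj,\mu)}$. By 3.3, for irreducible $W$,
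\[
W*\bar E_{\bj,\mu}\in\cC^{\ge\omega(\bj,\mu)+\wt(W)/2}.
\]

We use the following remark. Let $h$ be a triangulated functor from finite length representations with a given cuspidal support to bounded complexes. Suppose that each irreducible object embeds in an object whose image lies in degrees $\ge c$. Then the image of every object lies in degrees $\ge c$. Indeed, take an irreducible object whose image reaches the lowest degree. Its lowest cohomology group injects into that of any object containing it.

Every irreducible representation of a split group embeds in some $\bar E_{\bj,0}$. Apply the remark to the functor
\[
(\pi_l)\mapsto\RHom\bigl(E_{\bi,\lambda},W*((\chi_{\kappa_1}*\pi_1)\circ\dots\circ(\chi_{\kappa_r}*\pi_r))\bigr),
\]
one variable at a time. Taking $\pi_l=\St(\Delta_l)$ and using 10.2, we get
\[
W*(\tau_{\Delta_1,\kappa_1}\circ\dots\circ\tau_{\Delta_r,\kappa_r})\in\cC^{\ge\omega_w+\wt(W)/2}.
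\]
Every irreducible representation of $G_b$ embeds in one induced from its cuspidal support. A second use of the remark shows that $W*i_{b!}\rho$ lies in the same class, when $m_w(\rho)\ne0$.

Finally use the resolution of $\Pi_{w'}$. If $\Ext^j(\cS_{w'},W\otimes\cF_\rho)\ne0$, then
\[
j\ge\tfrac12\wt(W)+\omega_w-\omega_{w'}.
\]
Choose $w'$ with $m_{w'}(\pi)\ne0$. By \eqref{ss}, this is the inequality 4.2(1). \qed

\section{The Zelevinsky involution}

We prove 4.2(2). Identify $A_{i^\vee}$ with $A_i$. Then $d$ and $d^\vee$ have the same group $H$, and the space $V$ of $d^\vee$ is $V^*$.

\no{12.1.} Represent $\cO_X$ by the Koszul algebra $R=\cO(\fh)\otimes\mathrm{Sym}(V^*)\otimes\bigwedge(V^*[1])$. Its odd generators $\epsilon_y$, for $y\in V^*$, satisfy $d\epsilon_y=y\circ\mathrm{ad}\,u$. For an equivariant dg $R$-module $M$, let
\[
\Kos(M)=M\otimes\textstyle\bigwedge(V^*[1])
\]
be the Koszul complex of the linear functions on $V$. Write $\vartheta_y$ for its new odd generators.

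Contraction with $z\in V$ is a closed operator on $\Kos(M)$ of degree $1$. The operator $\epsilon_y-\vartheta_{y\circ\mathrm{ad}\,u}$ is closed of degree $-1$. Together they define an action of the Clifford algebra $\Cl$ of $V\oplus V^*$ over $\cO(\fh)$, for the form $-\langle y,[u,z]\rangle$.

The map $\Cl\to\End_R(\Kos R)$ is a quasi-isomorphism, since both sides reduce to $\cO(\fh)\otimes\bigwedge V\otimes\bigwedge V^*$. The objects $W\otimes\Kos R$ are compact generators of the complexes supported on $x=0$. So $\Kos$ is fully faithful, from derived $x$-complete complexes to equivariant dg $\Cl$-modules. Coherent complexes are $x$-complete, because their weights are bounded below and $V^*$ has weight $2$. Hence $\Kos$ is fully faithful on $D^b_{\rm coh}(X)$.

\no{12.2.} Consider a product as in 2.2. Let $N\subset V_P$ be the subspace that acts by zero on the associated graded, and put $V_M=V_P/N$. Let $\Cl_P$ be the subalgebra over $\cO(\mathfrak p)$ generated by $V_P\oplus N^\perp$. It maps onto the Clifford algebra of $V_M\oplus V_M^*$. Write $\det(L[a])=(\det L)[a\dim L]$. We claim that
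\begin{equation}\label{dirac}
\Kos(M_1\circ\dots\circ M_r)\simeq f_*\Bigl(\Cl\otimes_{\Cl_P}\bigl(\boxtimes\,\Kos M_l\otimes\det(V_P^\perp[1])\bigr)\Bigr),
\end{equation}
where $f:\mathfrak p/P\to\fh/H$, and the modules $\Kos M_l$ are pulled back to $\mathfrak p$.

Indeed $V_M^*=N^\perp/V_P^\perp$. So $\bigwedge V_M^*\otimes\det V_P^\perp$ is a $P$-stable subspace of $\bigwedge V^*$. This embeds the inner factor of \eqref{dirac} as a subcomplex of the Koszul complex of $q^*(\boxtimes M_l)$. On this subcomplex $N$ and $V_P^\perp$ act by zero, and $\Cl_P$ acts through its quotient. The induced map from $\Cl\otimes_{\Cl_P}(-)$ is a quasi-isomorphism. To see this, choose a splitting of $V$ and contract the Koszul complex of $\mathrm{Sym}(N^*)$. What is left is $\boxtimes\,\Kos M_l\otimes\bigwedge N^*\otimes\bigwedge V_P^\perp$, which the remaining generators of $\Cl$ generate freely from our subcomplex.

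\no{12.3.} The algebras $\Cl$ of $d$ and $d^\vee$ are identified by $z\mapsto-z$, $y\mapsto y$, and so are the subalgebras $\Cl_P$. The only difference is that the degrees $\pm1$ are exchanged. As $V$ has weight $-2$ and $V^*$ has weight $2$, the exchange amounts to replacing the degree by $\deg+\wt$. (We allow real degrees; this only adds copies of the category.)

Let $\Psi$ be the equivalence that first tensors by $\det(V[-1])$ and then regrades in this way. Then
\[
\Psi(W\otimes-)=W\otimes\Psi(-)[-\wt(W)].
\]
The equivalence $\Psi$ commutes with the products \eqref{dirac}. Indeed
\[
\det(V_P^\perp[1])\otimes\det(V[-1])=\det(V_M[-1])\otimes\det(N[-1]),
\]
and regrading turns $\det(N[-1])$ into $\det(N[1])$, which is the twist in \eqref{dirac} for $d^\vee$.

For a brick of length $m$, $\Kos\,\cB_{\Delta,\kappa}$ is $k[[t]]\otimes\chi_\kappa$ in degree zero, and the generators of $\Cl$ act by zero. Read in the reverse order of the letters, the character $\chi_\kappa\otimes\det V$ has partial sums $\lfloor a\kappa/m\rfloor+1=\lceil a\kappa/m\rceil$, for $0<a<m$. So it is the character $\chi_\kappa$ of $\Delta^\vee$. Its new degree is
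\[
(m-1)+\wt(\chi_\kappa)-2(m-1)=\kappa\,\wt(\Delta).
\]
It follows that, for every $w$,
\[
\Psi\,\Kos\,\cS_w\simeq\Kos\,\cS_{w^\vee}[-e(w)].
\]

\no{12.4.} The complex $\cF_\rho$ is built from the $\cS_w$ with $e(w)=e(\rho)$. By 4.1(1) and the equality $m_{w^\vee}(\rho^*)=m_w(\rho)$, we get $\Psi\,\Kos\,\cF_\rho\simeq\Kos\,\cF_{\rho^*}[-e(\rho)]$. Therefore
\[
\Ext^j(\cS_{w'},W\otimes\cF_\rho)\simeq\Ext^{\,j-\wt(W)-e(\rho)+e(w')}(\cS_{w'^\vee},W\otimes\cF_{\rho^*}).
\]
In the decomposition \eqref{dec} for $d^\vee$, the coefficient of $W$ is $\sigma_W^\vee$. Now \eqref{ss} and 1.3 give 4.2(2). \qed

\section{Cancellation in the alternating sum}

We prove Theorem 3. Denote by $0,1,2$ the characters $|\cdot|^{-1},1,|\cdot|$. Then $d=(1,2,1)$ and $\rho=\St([0,2])\times1$. Take the word $\bi=(1,2,0,1)$. There are five irreducible representations with this cuspidal support. The only one whose Jacquet module contains $\bi$ is the Speh representation $\pi$ attached to the segments $[0,1]$ and $[1,2]$, and it contains $\bi$ once. So $\pi$ has multiplicity $\dim\Ext^j(\cS_{\bi,0},W\otimes\cF_\rho)$ in $H^j(i_1^*(W*\rho))$.

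\emph{The Euler characteristic is $\le0$ for every $W$.} The sheaf $W*\rho$ is filtered by objects $(\chi*\St)\circ\bar E_{1,e}$. Let $e\ne0$. By 7.4 and (S1), the perfect complex $\RHom(E_{\bi,0},(\chi*\St)\circ E_{1,e})$ of $k[[t]]$-modules is torsion. So its fibre has Euler characteristic zero.

Let $e=0$. By \eqref{ell}, the stalk is $\pi_D\times1$, in a degree congruent to $|D|$ modulo $2$. Deleting a letter $1$ from $\bi$ leaves $(2,0,1)$ or $(1,2,0)$, and both have $|D|=1$. So every contribution is negative or zero.

\emph{$\Ext^0\ne0$ for some $W$.} Work on the open set where $x_0:A_0\to A_1$ and $x_1:A_1\to A_2$ are both nonzero, and put $z=x_1x_0$. A flag of type $\bi$ is a line in $A_1$ that contains $\mathrm{im}\,x_0$ and is contained in $\ker x_1$. It exists exactly on the orbit $z=0$, and there it is unique. So $\cS_{\bi,0}=\cO/z$ on our open set.

By 4.1(3), $\cF_\rho$ is the structure sheaf of the following locus. Put $L=\ker x_1$. We require that $u_0=u_2=0$, that $u_1$ be a map $y:A_1/L\to L$, and that $yz=0$. Locally $y$ is a nonzero section of $\cF_\rho$ killed by $z$. Hence the sheaf $H^0R\mathcal Hom(\cS_{\bi,0},\cF_\rho)$ is nonzero. As $X$ is the quotient of an affine scheme by $H$, we get $\Ext^0(\cS_{\bi,0},W\otimes\cF_\rho)\ne0$ for some irreducible $W$.

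For this $W$, some odd Ext group must also be nonzero. Choose an irreducible $\xi$ whose restriction to the Levi subgroup $H\subset GL_4$ contains $W$. The group $W_K$ acts on $\sigma_W$ by a single character $\sigma$. By \eqref{ss}, $\pi\otimes\sigma$ occurs both in $\cH^0_{1,1,\xi}[\rho]$ and in an odd degree. \qed

\end{document}
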